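# Sharp and Robust Symmetry Breaking for the Rotor Model on Nonamenable Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rotor (XY) model on an arbitrary nonamenable unimodular transitive graph, for instance any Cayley graph of a nonamenable group. We prove that its phase transition is sharp: the rotation symmetry is broken as soon as the coupling exceeds the value at which the susceptibility diverges. The symmetry breaking is always robust in the sense of Pemantle and Steif, and the critical exponents take their mean-field values $\gamma=1$, $\beta=1/2$, $\delta=3$. No perturbative hypothesis, infrared bound or bubble condition is used. Sharpness is false for this model on $\mathbb Z^2$, so the geometry has to enter the proof. It does so through a positive semidefinite kernel supplied by the Lee–Yang theorem.

## 1. The model and the main results

On a tree, the critical point of a spin system can often be found by a linear computation. Pemantle and Steif [PS] showed that for Heisenberg and Potts models this computation locates the *robust* phase transition, the one that survives any fixed weakening of the couplings at the boundary. For the rotor model with coupling $J$, the threshold is reached when the branching number times $I_1(J)/I_0(J)$ equals one. They conjectured that Heisenberg models on trees have no other transition, and they proposed the study of robustness on general graphs. For Potts models this study was taken up in [vE, HJL].

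On a transitive graph with cycles, the linear threshold is the point at which the susceptibility diverges. Whether order begins at that point is the question of *sharpness*. For the Ising model the answer is yes on every transitive graph [ABF, DT]. With a continuous symmetry there can be no such general theorem, since the rotor model on $\mathbb Z^2$ has a whole interval of couplings with infinite susceptibility and no magnetization [FS]. We show that nonamenability excludes such an interval.

Let $\Gamma=(V,E)$ be an infinite connected graph with degrees at most $d$, and fix $o\in V$. For finite $\Lambda\subset V$, the rotor model with coupling $J\ge0$ and field $h\ge0$ is the probability measure on $(\mathbb R/2\pi\mathbb Z)^\Lambda$ with density proportional to
$$\exp\Big(J\sum_{xy\in E,\ x,y\in\Lambda}\cos(\theta_x-\theta_y)+h\sum_{x\in\Lambda}\cos\theta_x\Big).$$
By Ginibre's inequality these measures converge as $\Lambda\uparrow V$ to a state $\langle\cdot\rangle_{J,h}$. Put
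$$m(J,h)=\langle\cos\theta_o\rangle_{J,h},\qquad m^*(J)=\lim_{h\downarrow0}m(J,h),\qquad \chi(J)=\tfrac12\sum_{x\in V}\langle\cos(\theta_o-\theta_x)\rangle_{J,0}.$$

Now take $h=0$, set the spins outside $\Lambda\ni o$ equal to $0$, and give the edges leaving $\Lambda$ the coupling $J'\in(0,J]$. Let $f^{J'}_\Lambda$ be the resulting density of $\theta_o$ with respect to the uniform distribution. The following notions are those of [PS], transferred to a general graph.

**Definition 1.1.** At coupling $J>0$ and at the vertex $o$, the model has

- *symmetry breaking* (SB) if $\theta_o$ is not uniform in some zero-field Gibbs state;
- *symmetry breaking with plus boundary conditions* (SB+) if $\inf_n\|f^J_{\Lambda_n}-1\|_\infty>0$ for some sequence $\Lambda_n\uparrow V$;
- a *robust phase transition* (RPT) if $\inf_{\Lambda\ni o}\|f^{J'}_\Lambda-1\|_\infty>0$ for every $J'\in(0,J]$.

**Proposition 1.2.** *On every graph of bounded degree, each of SB, SB+ and RPT is equivalent to $m^*(J)>0$.*

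This follows quickly from classical correlation inequalities, chiefly the one in [MMP]. The difficulty is to decide when $m^*(J)>0$.

Suppose that $\Gamma$ is transitive of degree $d$. Let $P$ be the transition operator of simple random walk and $\rho$ its norm on $\ell^2(V)$. The graph is *nonamenable* if $\rho<1$. It is *unimodular* if it satisfies the mass transport principle
$$\sum_xF(o,x)=\sum_xF(x,o)$$
for every automorphism-invariant $F\ge0$. All Cayley graphs are unimodular; see [LP].

**Theorem 1.3.** *Let $\Gamma$ be transitive, unimodular and nonamenable. There are $J_c\in(0,\infty)$ and constants $c,C>0$, the latter depending only on $d$ and $\rho$, with the following properties.*

*(i) There is no symmetry breaking for $J\le J_c$, and there is a robust phase transition for $J>J_c$.*

*(ii) $\chi(J)<\infty$ if and only if $J<J_c$, and in that case*
$$\frac1{d\,(J_c-J)}\le\chi(J)\le\frac C{J_c-J}.$$

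*(iii) $c\,h^{1/3}\le m(J_c,h)\le C\,h^{1/3}$ for $0<h\le1$.*

*(iv) $c\,(J-J_c)^{1/2}\le m^*(J)\le C\,(J-J_c)^{1/2}$ for $J_c\le J\le J_c+1$.*

*Remarks.* (1) On a regular tree, $\langle\cos(\theta_o-\theta_x)\rangle_{J,0}=(I_1(J)/I_0(J))^{|x|}$, so $J_c$ is the threshold of [PS]. The theorem also covers regular hyperbolic tessellations and the product of a regular tree of degree at least three with $\mathbb Z^2$.

(2) Earlier results on nonamenable graphs concern percolation and discrete spins. Schonmann [S] obtained mean-field exponents when the graph is sufficiently nonamenable. Hutchcroft [H] proved continuity of the Ising transition on the graphs of Theorem 1.3. For percolation, [O] shows that the critical connectivity operator is bounded on $\ell^2$. Sharpness for general real-valued spins is treated in [PV]. For the rotor model, [DMPS] gives mean-field estimates on the high-temperature side for spread-out couplings on Euclidean lattices of dimension above four. We know of no earlier sharpness theorem for a continuous symmetry on general nonamenable graphs.

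(3) Only circle-valued spins are treated here. Also, part (i) concerns symmetry breaking, and we do not claim uniqueness of the Gibbs state for $J\le J_c$.

The proof is organized around the kernel
$$\Delta_{uv}=\langle e^{i\theta_u}\rangle\langle e^{i\theta_v}\rangle-\langle e^{i(\theta_u+\theta_v)}\rangle .$$
The Lee–Yang theorem makes $\Delta$ positive semidefinite, and its diagonal is at most $m^2$. A trace estimate in the spirit of Schramm's lemma (see [K, H]) then shows that $\Delta_{uv}/m^2$ is small at a distance which does not depend on $J$ or $h$. An inequality for random Eulerian orientations converts this into a response of order $m^2$ of $\langle\cos(\theta_u-\theta_v)\rangle$ to the field. That response drives an extrapolation argument of the kind introduced in [AF].

**Problem 1.4.** Extend Theorem 1.3 to nonunimodular graphs and to spins on higher-dimensional spheres.

Section 2 develops the correlation inequalities and a walk expansion, all valid on general graphs. Section 3 proves two technical theorems, and is the only place where nonamenability is used. Proposition 1.2 is proved in Section 4 and Theorem 1.3 in Section 5.

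## 2. Background and correlation inequalities

### 2.1 Finite systems

A *finite system* consists of a finite set $\Lambda$, couplings $J_{xy}\ge0$ and fields $h_x\ge0$. For $a\in\mathbb Z^\Lambda$, let $Z_a$ be the integral of $e^{ia\cdot\theta}$ times the Boltzmann weight against normalized Haar measure, and let $Z=Z_0$. We identify a vertex with its indicator in $\mathbb Z^\Lambda$. With $\sigma_x=e^{i\theta_x}$, define the real numbers
$$m_u=\langle\sigma_u\rangle,\qquad g_{uv}=\langle\sigma_u\bar\sigma_v\rangle,\qquad q_{uv}=\langle\sigma_u\sigma_v\rangle,$$
$$G_{uv}=\tfrac12(g_{uv}-q_{uv})=\langle\sin\theta_u\sin\theta_v\rangle,\qquad \Delta_{uv}=m_um_v-q_{uv}.$$
For any quantity $F$, we write $\delta F=F(h)-F(h/2)$ for its decrease when all the fields are halved.

We use the following known facts.

**(G1)** $\langle\cos(a\cdot\theta)\rangle$ is nonnegative and is nondecreasing in every coupling and field [Gi].

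**(G2)** $Z(h)Z(h/2)\,\delta\langle\cos(a\cdot\theta)\rangle$ is an entire power series in the couplings and fields with nonnegative coefficients.

**(MMP)** If each field term is replaced by $h_x\cos(\theta_x-\tau_x)$, with arbitrary angles $\tau_x$, then the new expectation of $e^{ia\cdot\theta}$ has modulus at most the old one [MMP].

**(LY)** Replace the field terms by $\frac12\sum_x(\xi_x\sigma_x+\zeta_x\bar\sigma_x)$. The partition function $Z(\xi,\zeta)$ is nonzero when all $\xi_x$ and $\zeta_x$ have positive real part. This goes back to [DN, LS] and is the two-component case of [L, Theorem 1.1].

Fact (G2) is what Ginibre's proof gives. Write the two configurations as $\theta=\alpha-\beta$ and $\theta'=\alpha+\beta$. Then
$$\cos a\cdot\theta+\cos a\cdot\theta'=2\cos(a\cdot\alpha)\cos(a\cdot\beta),\qquad \cos a\cdot\theta-\cos a\cdot\theta'=2\sin(a\cdot\alpha)\sin(a\cdot\beta),$$
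and the field term at $x$ is $\frac32h_x\cos\alpha_x\cos\beta_x+\frac12h_x\sin\alpha_x\sin\beta_x$. After the exponential is expanded, every integral is a square.

Integration by parts along a simultaneous rotation of all spins gives the Ward identity
$$m_u=\sum_xh_xG_{ux}.\tag{2.1}$$

### 2.2 Random orientations

Add a ghost vertex $\mathfrak g$, and let $M$ be a multigraph on $\Lambda\cup\{\mathfrak g\}$. Let $N_M(a)$ count the orientations of $M$ with net outflow $a_x$ at each $x\in\Lambda$, parallel edges being distinguished. Orientations with $a=0$ are called *balanced*. For an edge $f$ at the ghost, put $s_f=1$ if it points to $\mathfrak g$ and $s_f=-1$ otherwise.

**Lemma 2.1.** *Suppose $M$ has a balanced orientation, and choose one uniformly. For distinct ghost edges put $\pi_{ff'}=-\mathbb E[s_fs_{f'}]$. Then $\pi_{ff'}\ge0$ and $\sum_{f'\ne f}\pi_{ff'}=1$. For distinct $f_1,f_2,f$,*
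$$\pi_{f_1f}\,\pi_{f_2f}\le\pi_{f_1f_2}.$$

**Proof.** At each vertex of $\Lambda$, match the incoming edges to the outgoing ones uniformly at random. Every balanced orientation has the same number of such matchings. Hence, given the resulting decomposition into unoriented trails, the trails are oriented independently and uniformly. It follows that $\pi_{ff'}$ is the probability that $f$ and $f'$ are the two ends of one trail. This gives the first two assertions.

Let $s,s'$ be independent uniform balanced orientations. Condition on the set of edges where they differ and on their common values elsewhere. The restriction of $s$ to that set is a uniform balanced orientation of it, so the first assertion gives
$$\mathbb E\big[(s_{f_1}-s'_{f_1})(s_{f_2}-s'_{f_2})(1-s_fs'_f)\big]\le0.$$
Odd moments vanish by reversal of all edges. The left side therefore equals $-2\pi_{f_1f_2}+2\pi_{f_1f}\pi_{f_2f}$. $\square$

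Similar switching arguments appear in [CLL] for the six-vertex model and in [EL] for pairs of rotor currents. In the next lemma, the upper bound in (b) is the new ingredient. The other inequalities are of a classical type (compare [D, BFS]) and come out of the same computation.

**Lemma 2.2.** *In every finite system the following hold.*

*(a) $0\le\Delta_{uv}\le G_{uv}\le\frac12$.*

*(b) $G_{uv}$ is nonincreasing in each field. Moreover, with $D=\sum_xh_x\,\partial/\partial h_x$,*
$$0\le D(q_{uv}-g_{uv})\le3\sqrt{m_um_v\Delta_{uv}}.$$

*(c) $\partial m_x/\partial J_{uv}=\partial g_{uv}/\partial h_x\le m_uG_{vx}+m_vG_{ux}$.*

**Proof.** Regard $h_x$ as the coupling of $x$ to $\mathfrak g$. Expanding the Boltzmann weight gives
$$Z_a=\sum_Mw(M)N_M(a),\qquad w(M)=\prod_e\frac{(J_e/2)^{M_e}}{M_e!}.$$
A product $Z_aZ_b$ is thus a sum over multigraphs whose edges are oriented and coloured with two colours. Such a configuration is equivalent to a pair of orientations: the given one, and the one in which the second colour is reversed. Hence
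$$Z_aZ_b=\sum_Mw(M)\,N_M(a+b)\,N_M(a-b).\tag{2.2}$$
In particular,
$$\frac{\partial}{\partial h_x}\frac{Z_a}Z=\frac1{2Z^2}\sum_Mw(M)\big(N_M(a+x)-N_M(a-x)\big)^2.\tag{2.3}$$
Multiply by $h_x$ and absorb this factor by adding to $M$ a ghost edge at $x$. We obtain
$$h_x\frac{\partial}{\partial h_x}\frac{Z_a}Z=\frac1{Z^2}\sum_Mw(M)\sum_{f}\Big(\sum_ss_f\Big)^2,\tag{2.4}$$
where $f$ runs over the ghost edges of $M$ at $x$, and $s$ over the orientations of $M$ with outflow $a$.

Add to $M$ two ghost edges, labelled $1$ and $2$, at $u$ and $v$. Let $T$ be the number of balanced orientations of the enlarged multigraph. When $T>0$, let $\pi$ be as in Lemma 2.1 and put $p=\pi_{12}$. Orientations of $M$ with outflow $u\pm v$ correspond to $s_1=-1$, $s_2=\mp1$. For these,
$$N_M(u\pm v)=\tfrac T4(1\mp p),\qquad \sum_ss_f=\tfrac T4(\pi_{1f}\pm\pi_{2f}).$$
Let $\nu$ give $M$ the mass $w(M)T^2/(16Z^2)$. By (2.2),
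$$g_{uv}=\nu[(1+p)^2],\qquad q_{uv}=\nu[(1-p)^2],\qquad m_um_v=\nu[1-p^2].$$
So $\Delta_{uv}=2\nu[p(1-p)]$ and $G_{uv}=2\nu[p]$. Together with $q_{uv}\ge0$, this proves (a).

By (2.4),
$$h_x\frac{\partial}{\partial h_x}(q_{uv}-g_{uv})=4\,\nu\Big[\sum_{f\text{ at }x}\pi_{1f}\pi_{2f}\Big]\ge0.$$
Summing over all ghost edges of $M$, Lemma 2.1 and the Cauchy–Schwarz inequality give
$$\sum_f\pi_{1f}\pi_{2f}\le\sqrt p\sum_f\sqrt{\pi_{1f}\pi_{2f}}\le\sqrt p\,(1-p).$$
Also
$$\nu[\sqrt p\,(1-p)]^2\le\nu[p(1-p)]\;\nu[1-p]\le\tfrac12\Delta_{uv}\,m_um_v.$$
This proves (b).

For (c), add three ghost edges $1,2,3$ at $u,v,x$, and define $T$ and $\pi$ for this multigraph. Then
$$N_M(\epsilon_1u+\epsilon_2v+\epsilon_3x)=\tfrac T8\Big(1-\sum_{i<j}\epsilon_i\epsilon_j\pi_{ij}\Big).$$
With $\nu'(M)=w(M)T^2/(64Z^2)$, formulas (2.3) and (2.2) give
$$\frac{\partial g_{uv}}{\partial h_x}=2\nu'[(\pi_{13}-\pi_{23})^2],\qquad m_uG_{vx}=2\nu'[\pi_{23}+\pi_{12}\pi_{13}]\ge2\nu'[\pi_{23}^2].$$
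Likewise $m_vG_{ux}\ge2\nu'[\pi_{13}^2]$, and (c) follows. $\square$

We record two consequences. By (2.1) and (b),
$$m_u(\lambda h)\ge\lambda\,m_u(h)\qquad(0\le\lambda\le1).\tag{2.5}$$
By (G1), (b) and (a),
$$0\le g_{uv}(h)-g_{uv}(\lambda h)\le q_{uv}(h)\le m_u(h)\,m_v(h)\qquad(0\le\lambda\le1).\tag{2.6}$$

### 2.3 Positive semidefiniteness

The next argument is the usual one for logarithms of hyperbolic polynomials; compare [Gü].

**Lemma 2.3.** *Suppose all fields are positive. Let $y\in\mathbb R^\Lambda$ and $Y=\sum_xy_x\sigma_x$. Then*
$$\Delta(y,y):=\sum_{u,v}y_uy_v\Delta_{uv}\ge0,$$
*and the third cumulant of $Y$ satisfies $|K_3(Y)|\le2\Delta(y,y)^{3/2}$.*

**Proof.** The function $F(t)=\langle e^{tY}\rangle=Z(h+2ty,h)/Z$ is entire of exponential type. Rotating all spins shows that $Z(\lambda\xi,\bar\lambda\zeta)=Z(\xi,\zeta)$ for $|\lambda|=1$. If $t$ is not real, choose such a $\lambda$ with $\operatorname{Re}\lambda>0$ and $\operatorname{Re}(\lambda t)=0$. Then (LY) gives $F(t)\ne0$.

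Thus the zeros $t_j$ of $F$ are real. By Hadamard's factorization, the $n$th cumulant of $Y$ is $-(n-1)!\sum_jt_j^{-n}$ for $n\ge2$. The second cumulant is $-\Delta(y,y)$, and both assertions follow. $\square$

### 2.4 Local comparison

**Lemma 2.4.** *There is an absolute constant $C$ such that the following hold in every finite system with $\max_xm_x\le m$.*

*(a) Multiply some couplings and fields by factors in $[\frac12,2]$. Let $S$ be the sum of the absolute changes, and let $\tilde g$ refer to the new system. Then*
$$\delta\tilde g_{uv}\le Ce^{CS}m\sqrt{\delta g_{uv}}\qquad\text{and}\qquad\delta g_{uv}\le Ce^{CS}m\sqrt{\delta\tilde g_{uv}}.$$

*(b) Let $e_1,\dots,e_n$ be a self-avoiding path from $u$ to $v$ whose couplings are at least $b\in(0,1]$. Then*
$$\delta g_{uv}\le C\,(8n/b)^n\,m\,\max_i\sqrt{\delta g_{e_i}}.$$

**Proof.** (a) Let $W(\lambda)$ be $Z(h)Z(h/2)\,\delta g_{uv}$, viewed as a function of the vector $\lambda$ of multipliers. By (G2) and the Cauchy–Schwarz inequality,
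$$W(\lambda)^2\le W(1)W(\lambda^2),\qquad W(1)^2\le W(\lambda)W(\lambda^{-1}).$$
For each of $\lambda,\lambda^2,\lambda^{-1}$, the total change of the parameters is at most $3S$. So each partition function changes by a factor between $e^{-3S}$ and $e^{3S}$.

In each of these systems the largest magnetization is at most $4e^{3S}m$. Indeed, the fields contribute a factor at most $4$ by (G1) and (2.5), while $\partial m_x/\partial J_e\le\max_ym_y$ by Lemma 2.2. By (2.6), $\delta g_{uv}$ is at most $16e^{6S}m^2$ in these systems. Both inequalities follow.

(b) Let $X_i$ be the cosine of the angle difference across $e_i$. For $t\in\mathbb C^n$, let $A(t)$ and $B(t)$ be the expectations of $\exp\sum_it_iX_i$ with fields $h$ and $h/2$ respectively. Put $W_i=B\,\partial_iA-A\,\partial_iB$, and let $\tau=b/(4n)$.

By (G2), $W_i$ is a power series with nonnegative coefficients in the variables $J_{e_j}+t_j$. Hence, on the polydisc $|t_j|\le\tau$, part (a) gives
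$$|W_i(t)|\le W_i(\tau,\dots,\tau)\le Cm\sqrt{\delta g_{e_i}}.$$
On this polydisc $|B-1|\le e^{1/4}-1<\frac13$. Integrating $\partial_i(A/B)=W_i/B^2$ along rays from the origin yields
$$|A-B|\le Cm\max_i\sqrt{\delta g_{e_i}}.$$
Cauchy's estimate for $\partial_1\cdots\partial_n(A-B)$ at the origin now gives
$$\delta\langle X_1\cdots X_n\rangle\le C\tau^{-n}m\max_i\sqrt{\delta g_{e_i}}.$$
The product $X_1\cdots X_n$ is an average of $2^n$ functions $\cos(a\cdot\theta)$, one of which is $\cos(\theta_u-\theta_v)$. Each has $\delta\langle\cos(a\cdot\theta)\rangle\ge0$, so (b) follows. $\square$

### 2.5 The walk expansion

We need the representation of Brydges, Fröhlich and Spencer [BFS], and derive the version we use. Let $\Lambda\subset V$ be finite, with coupling $J$ on the edges of $\Gamma$.

For $\ell:\Lambda\to[0,1)$, put $\phi_x=\sqrt{1-\ell_x}\,\sigma_x$ and
$$[F]^\ell=\int F(\phi,\bar\phi)\exp\Big(J\sum_{xy}\operatorname{Re}\phi_x\bar\phi_y+\sum_xh_x\operatorname{Re}\phi_x\Big),$$
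$$\langle F\rangle^\ell=\frac{[F]^\ell}{[1]^\ell},\qquad R(\ell)=\frac{[1]^\ell}{[1]^0}.$$
Set $R(\ell)=0$ if some $\ell_x\ge1$. If $F$ is a monomial, then $[F]^\ell$ is nonincreasing in $\ell$.

We define $m^\ell,g^\ell,q^\ell,\Delta^\ell$ with $\phi$ in place of $\sigma$. The angles form a finite system with reduced couplings and fields, to which the preceding lemmas apply. In particular, $m_x^\ell\le\sqrt{1-\ell_x}\,m_x$. By homogeneity, Lemma 2.2(b) and (2.6) hold with the superscript $\ell$.

A *walk* $\omega$ is a nearest-neighbour path $x_0,\dots,x_n$ with holding times $t_0,\dots,t_n>0$. It has $n(\omega)=n$ jumps, duration $|\omega|=\sum t_i$ and local times $\ell^\omega$. We abbreviate the superscript $\ell^\omega$ to $\omega$. Let $d\omega$ denote summation over paths and integration against $(J/2)^n\,dt_0\cdots dt_n$. On walks starting at $u$, define
$$\mu_u(d\omega)=\tfrac12h_{x_n}R(\ell^\omega)\,d\omega.$$

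**Lemma 2.5.** *If $F$ is a polynomial in the variables $\phi_x$ alone, then*
$$R(\ell)\langle\phi_uF\rangle^\ell=\sum_x\frac{h_x}2\int_{u\to x}R(\ell+\ell^\omega)\,\langle F\rangle^{\ell+\ell^\omega}\,d\omega.\tag{2.7}$$
*In particular, $\langle\sigma_uF\rangle=\int\langle F\rangle^\omega\,\mu_u(d\omega)$, and $\mu_u$ has mass $m_u$. Moreover,*
$$2G_{ux}=\int_{u\to x}R(\ell^\omega)\,d\omega.\tag{2.8}$$

**Proof.** For an entire function $\Phi(\phi,\bar\phi)$, the mean of $\phi\Phi$ over the circle $|\phi|^2=v$ equals the integral over $v'\in[0,v]$ of the mean of $\partial\Phi/\partial\bar\phi$ over $|\phi|^2=v'$. This is checked on monomials. Therefore
$$[\phi_uF]^\ell=\int_0^{1-\ell_u}\Big[\frac{\partial F}{\partial\bar\phi_u}+\Big(\frac J2\sum_{y\sim u}\phi_y+\frac{h_u}2\Big)F\Big]^{\ell+s\mathbf 1_u}ds.\tag{2.9}$$
Iterate this identity on the terms containing $\phi_y$. The total time is at most $|\Lambda|$, so the remainder after $n$ steps is $O((dJ|\Lambda|)^n/n!)$. This proves (2.7).

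For $F=\bar\phi_x$ the iteration gives
$$g_{ux}=\int_{u\to x}R(\ell^\omega)\,d\omega+\int m_x^\omega\,\mu_u(d\omega).$$
The last term is $q_{ux}$, which proves (2.8). $\square$

From here on the field is a constant $h>0$. Cut the walk at one of its jumps, and apply (2.7) to the second piece and (2.8) to the first. By (2.1),
$$\int n(\omega)\,\mu_u(d\omega)\le\frac{dJ}h,\qquad\text{and hence}\qquad\sum_{x:\,\operatorname{dist}(u,x)\ge n}G_{ux}\le\frac{dJ}{h^2n}.\tag{2.10}$$

These bounds are uniform in $\Lambda$, and they allow us to let $\Lambda\uparrow V$. For finitely supported $\ell$, the quantity $R(\ell)\langle F\rangle^\ell$ is the expectation of a continuous local function, so it converges. Bounded convergence handles walks with a bounded number of jumps. The remaining walks are handled by (2.10) and $R(\ell+\ell^\omega)\le R(\ell^\omega)$. Thus (2.1) and (2.7)–(2.10) hold in infinite volume. So do (2.5), (2.6), Lemma 2.2(a), the integrated form of Lemma 2.2(b), and Lemmas 2.3 and 2.4.

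We shall use three further consequences of the expansion.

First, let $\omega_{\le s}$ be the walk stopped at time $s$. Applying (2.7) to the remainder gives, for $\Phi\ge0$,
$$\int\mu_u(d\omega)\int_0^{|\omega|}\Phi(\omega_{\le s})\,ds=\sum_x\int_{u\to x}R(\ell^\omega)\,m_x^\omega\,\Phi(\omega)\,d\omega.\tag{2.11}$$

Second, for $0<\varepsilon<1$,
$$\mu_u(\ell_x^\omega>1-\varepsilon)\le(1+dJ)\sqrt\varepsilon\,m_x.\tag{2.12}$$
To see this, cut the walk when its local time at $x$ reaches $1-\varepsilon$. By (2.7), the remainder contributes a factor at most $\sqrt\varepsilon\,m_x$. The first piece either has no jumps or is determined by its part before the last jump into $x$. Since $R$ is nonincreasing, its total weight is at most $1+\frac J2\sum_{y\sim x}2G_{uy}\le1+dJ$.

Third, write $R_h$ to display the field. For $0<h'<h$, differentiation of $\log R$ along the walk gives
$$\log\frac{R_{h'}(\ell^\omega)}{R_h(\ell^\omega)}=\int_0^{|\omega|}k(\omega_{\le s})\,ds.\tag{2.13}$$
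Here, for a walk ending at $x$ with local times $\ell$,
$$k=\frac1{2(1-\ell_x)}\Big[J\sum_{y\sim x}g^\ell_{xy}(t)+t\,m_x^\ell(t)\Big]_{t=h'}^{t=h}\ \ge0.$$

## 3. Two technical theorems

In this section $\Gamma$ is transitive, unimodular and nonamenable. Both theorems turn magnetization in a field into spontaneous magnetization. The first pays for this with a small increase of the coupling.

**Theorem 3.1.** *There is $C_1=C_1(d,\rho)$ such that, for $J\ge1/d$ and $h>0$,*
$$m^*\Big(J+\frac{C_1h}{m(J,h)}\Big)\ge\tfrac12m(J,h).$$

**Theorem 3.2.** *For each $\bar J$ there is $C_2=C_2(d,\rho,\bar J)$ with the following property. If $1/d\le J\le\bar J$, $0<h\le1$ and $m(J,h)^3\ge C_2h$, then $m^*(J)\ge\frac12m(J,h)$.*

Nonamenability enters through the next lemma.

**Lemma 3.3.** *Let $h>0$, $m=m(J,h)$, $r\ge1$ and $Y=\sum_xP^r(o,x)\sigma_x$. Then*
$$\sum_vP^r(o,v)\Delta_{ov}\le\rho^rm^2,\qquad\langle\sigma_oY^2\rangle\ge(1-9\rho^r)\,m^3.$$

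**Proof.** By Lemma 2.2(a) and (2.1), the row sums of $\Delta$ are at most $m/h$. So $\Delta$ is a bounded invariant operator on $\ell^2(V)$, and it is positive semidefinite by Lemma 2.3.

For bounded invariant operators put $\operatorname{Tr}A=A(o,o)$. The mass transport principle gives $\operatorname{Tr}AB=\operatorname{Tr}BA$, the sums converging absolutely by the Cauchy–Schwarz inequality. Hence
$$\operatorname{Tr}(P^r\Delta)=\operatorname{Tr}(\Delta^{1/2}P^r\Delta^{1/2})\le\rho^r\Delta_{oo}\le\rho^rm^2.$$
This is the first assertion.

With $y=P^r(o,\cdot)$, we likewise have $\Delta(y,y)=\operatorname{Tr}(P^{2r}\Delta)\le\rho^{2r}m^2$. For $\lambda=\rho^{-r}$, the vectors $\mathbf 1_o\pm\lambda y$ therefore have $\Delta$-seminorm at most $2m$. By Lemma 2.3, the joint cumulant satisfies
$$6\lambda^2|K_3(\sigma_o,Y,Y)|=|K_3(\sigma_o+\lambda Y)+K_3(\sigma_o-\lambda Y)-2K_3(\sigma_o)|\le36m^3.$$
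Insert these bounds in
$$\langle\sigma_oY^2\rangle=m^3-2m\Delta(\mathbf 1_o,y)-m\Delta(y,y)+K_3(\sigma_o,Y,Y).\qquad\square$$

Both theorems are proved by halving the field repeatedly. Write $m=m(J,h)$. For $\eta\in(0,\frac14]$, say that $(J,h)$ is an *$\eta$-drop* if
$$m(J,h/2)\le(1-\eta)\,m.$$
Let $r=r(\eta)$ be the least integer with $18\rho^{r/2}\le\eta/2$, so that $r=O(\log(1/\eta))$.

The letter $\kappa=\kappa(\eta)$ denotes a quantity of the form $\exp(-C\log^2(1/\eta))$. The constant $C$ may change from line to line. It depends only on $d$ and $\rho$, and in the proof of Theorem 3.2 also on $\bar J$. With $\eta_j=(j+2)^{-2}$,
$$\prod_{j\ge0}(1-\eta_j)=\tfrac12,\qquad\sum_{j\ge0}\frac{2^{-j}}{\kappa(\eta_j)}<\infty.\tag{3.1}$$

Finally, integrating Lemma 2.2(b) from $h/2$ to $h$ gives, for every finitely supported $\ell$,
$$\delta g^\ell_{uv}\ge q^\ell_{uv}(h)-m(J,h/2)^2-3m\int_{h/2}^h\sqrt{\Delta^\ell_{uv}(t)}\,\frac{dt}t.\tag{3.2}$$

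**Proof of Theorem 3.1.**

*Step 1: a drop forces a response on an edge.* Suppose $(J,h)$ is an $\eta$-drop. Take $\ell=0$ and $u=o$ in (3.2), and average over $v$ with law $P^r(o,\cdot)$. By Lemma 3.3 and Jensen's inequality, the average of $\delta g_{ov}$ is at least
$$(\eta-\rho^r-3\rho^{r/2})\,m^2\ge\eta m^2/2.$$
So $\delta g_{ov}\ge\eta m^2/2$ for some $v$ within distance $r$ of $o$. Apply Lemma 2.4(b), with $b=1/d$, to a geodesic from $o$ to $v$. By transitivity,
$$\sum_{y\sim o}\delta g_{oy}\ge\kappa m^2.\tag{3.3}$$

*Step 2: a differential inequality.* Fix $h$ and let $\psi(J)=\int_{h/2}^hm(J,t)\,dt$. Let $c(z;x,y)\ge0$ be the covariance of $\cos\theta_z$ and $\cos(\theta_x-\theta_y)$. In finite volume,
$$\frac{\partial m_o}{\partial J}=\frac12\sum_x\sum_{y\sim x}c(o;x,y),\qquad\frac{\partial g_{oy}}{\partial h}=\sum_zc(z;o,y).$$
The integrated form of the first identity passes to infinite volume as a lower bound, by Fatou's lemma. That of the second passes as an equality, by Lemma 2.2(c) and (2.10). The mass transport principle gives
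$$\sum_x\sum_{y\sim x}c(o;x,y)=\sum_z\sum_{y\sim o}c(z;o,y).$$
Thus, for $J'<J''$,
$$\psi(J'')-\psi(J')\ge\frac12\int_{J'}^{J''}\sum_{y\sim o}\delta g_{oy}\,dJ.$$

Suppose now that $J'\ge1/d$ and that $(J,h)$ is an $\eta$-drop for every $J\in[J',J'']$. By (3.3), the nondecreasing function $\psi$ satisfies
$$\frac{d\psi}{dJ}\ge\kappa m^2\ge\frac{4\kappa\psi^2}{h^2}$$
almost everywhere on this interval. Hence $1/\psi(J')\ge4\kappa(J''-J')/h^2$. Since $\psi(J')\ge h\,m(J',h)/4$ by (2.5), we conclude that
$$J''-J'\le\frac h{\kappa(\eta)\,m(J',h)}.\tag{3.4}$$

*Step 3: iteration.* With the function $\kappa$ of (3.4), put
$$h_j=2^{-j}h,\qquad a_j=m(J,h)\prod_{i<j}(1-\eta_i),\qquad J_0=J,\qquad J_{j+1}=J_j+\frac{2h_j}{\kappa(\eta_j)\,a_j}.$$
We claim that $m(J_j,h_j)\ge a_j$ for every $j$. If this held for $j$ and failed for $j+1$, monotonicity would make $(\tilde J,h_j)$ an $\eta_j$-drop for all $\tilde J\in[J_j,J_{j+1}]$. This contradicts (3.4).

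By (3.1), $a_j\ge m(J,h)/2$ and $J_j\le J+C_1h/m(J,h)$ for all $j$. Let $j\to\infty$. $\square$

**Proof of Theorem 3.2.** It suffices to show that every $\eta$-drop in the stated range of parameters satisfies
$$m^3\le h/\kappa(\eta).\tag{3.5}$$
Indeed, take $C_2>8\sup_j2^{-j}/\kappa(\eta_j)$. Induction on $j$, using (3.1) and (3.5), then shows that $m(J,2^{-j}h)\ge m/2$ and that $(J,2^{-j}h)$ is not an $\eta_j$-drop.

To prove (3.5), we bound from both sides the response of an edge at the start of a walk.

*Step 1: the upper bound.* Lemma 2.5 gives $m/h=\frac12\int R_h(\ell^\omega)\,d\omega$, the integral being over walks from $o$. Take $h'=h/2$ in (2.13), and use $R_{h'}-R_h\ge R_h\log(R_{h'}/R_h)$ and (2.11). This gives
$$m\ \ge\ 2m(J,h/2)-m\ \ge\ \sum_x\int_{o\to x}R_h(\ell^\omega)\,m_x^\omega\,k(\omega)\,d\omega.$$
Here $k(\omega)\ge\frac J2\sum_{y\sim x}\delta g^\omega_{xy}$. Also $m_x^\omega\ge\delta g^\omega_{xy}/m$, by (2.6).

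By mass transport, we may sum over the starting point of the walk instead of its endpoint. Reversing a walk preserves $d\omega$ and $\ell^\omega$. Therefore, for every vertex $x$,
$$\int\sum_{y\sim x}(\delta g^\omega_{xy})^2\,\mu_x(d\omega)\le\frac{m^2h}J.\tag{3.6}$$

*Step 2: a response in the presence of a walk.* Suppose $(J,h)$ is an $\eta$-drop. Under $\mathbb P$, let $\omega,u,v$ be independent, with $\omega$ of law $\mu_o/m$ and $u,v$ of law $P^r(o,\cdot)$.

For $t\in[h/2,h]$, let $\mu_o^t$ be the walk measure at field $t$. Lemmas 2.5 and 3.3 give
$$\sum_{u,v}P^r(o,u)P^r(o,v)\int\big(m(J,t)^2-q^\omega_{uv}(t)\big)\,\mu_o^t(d\omega)\le9\rho^r\,m(J,t)^3.$$
The integrand is at least $\Delta^\omega_{uv}(t)\ge0$, and $\mu_o\le2\mu_o^t$ by (2.13). Hence
$$\mathbb E\,q^\omega_{uv}(h)\ge(1-9\rho^r)m^2,\qquad\mathbb E\,\Delta^\omega_{uv}(t)\le18\rho^rm^2.$$
Since $3\sqrt{18}\log2<9$, inequality (3.2) yields
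$$\mathbb E\,\delta g^\omega_{uv}\ge(\eta-18\rho^{r/2})\,m^2\ge\eta m^2/2.$$
As $\delta g^\omega_{uv}\le m^2$, the event $\{\delta g^\omega_{uv}\ge\eta m^2/4\}$ has probability at least $\eta/4$.

*Step 3: localization to an edge.* Let $B$ be the union of fixed geodesics from $o$ to $u$ and from $o$ to $v$. Define $\varepsilon$ by
$$(2r+1)(1+d\bar J)\sqrt\varepsilon=\eta/8.$$
By Step 2 and (2.12), with probability at least $\eta/8$ we have both $\delta g^\omega_{uv}\ge\eta m^2/4$ and $\ell^\omega\le1-\varepsilon$ throughout $B$.

On this event the reduced couplings in $B$ are at least $\varepsilon/d$. Two-point functions of $\phi$ and of $\sigma$ in $B$ differ by factors in $[\varepsilon,1]$. Lemma 2.4(b), applied to a path from $u$ to $v$ in $B$, therefore gives an edge $xy$ of $B$ with $\delta g^\omega_{xy}\ge\kappa m^2$.

There are at most $(r+1)d^{r+1}$ choices for a geodesic from $x$ to $o$ of length at most $r$ together with a neighbour $y$ of $x$. So we can fix a geodesic $x=z_0,\dots,z_n=o$ with $n\le r$, a neighbour $y$ of $x$, and a set $\mathcal A$ of walks from $o$ with $\mu_o(\mathcal A)\ge\kappa m$, such that every $\omega\in\mathcal A$ satisfies
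$$\delta g^\omega_{xy}\ge\kappa m^2,\qquad\ell^\omega\le1-\varepsilon\ \text{ on }\{z_0,\dots,z_n,y\}.$$

*Step 4: moving the start of the walk.* Place the vertices $z_0,\dots,z_{n-1}$ in front of $\omega\in\mathcal A$, with holding times in $(0,\varepsilon/2)$. This produces, injectively, a walk $\omega'$ from $x$, and
$$d\omega'=(J/2)^n\,dt_0\cdots dt_{n-1}\,d\omega.$$
Passing from $\omega$ to $\omega'$ multiplies the reduced couplings and fields by factors in $[\frac12,1]$. Their total change is $S\le r(d\bar J+1)$. Thus $R(\ell^{\omega'})\ge e^{-S}R(\ell^\omega)$, and Lemma 2.4(a) gives $\delta g^{\omega'}_{xy}\ge\kappa m^2$.

The walks $\omega'$ have total $\mu_x$-mass at least $(J\varepsilon/4)^ne^{-S}\mu_o(\mathcal A)\ge\kappa m$. So the left side of (3.6) is at least $\kappa m^5$. This proves (3.5). $\square$

## 4. Proof of Proposition 1.2

Here $\Gamma$ need only have bounded degree. Let $m_\Lambda(\cdot)$ be the magnetization at $o$ in $\Lambda$, as a function of the fields. The plus boundary condition is the field
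$$b_x=J\,\#\{y\notin\Lambda:y\sim x\},$$
and its weakened version is $(J'/J)\,b$.

Suppose $m^*(J)>0$. Sending the fields outside $\Lambda$ to infinity in (G1) gives $m(J,h)\le m_\Lambda(h+b)$. Hence $m_\Lambda(b)\ge m^*(J)$. By (2.5),
$$\|f_\Lambda^{J'}-1\|_\infty\ge m_\Lambda\big((J'/J)\,b\big)\ge(J'/J)\,m^*(J)$$
for every $\Lambda\ni o$. This is RPT.

RPT clearly implies SB+. If SB+ holds, take a subsequential limit of the plus measures. It is a Gibbs state. Its marginal at $o$ is not uniform, because the densities $f^J_\Lambda$ are equicontinuous. So SB holds.

Finally, consider any boundary condition $\tau$ outside $\Lambda$, any $n\ge1$ and any $h>0$. Then
$$|\langle\sigma_o^n\rangle^\tau_\Lambda|\le\langle\sigma_o^n\rangle^+_\Lambda\le m_\Lambda(b)\le m_\Lambda(h+b)\le m_\Lambda(h)+\sum_xb_x\,G_{ox},$$
where $G$ is computed in $\Lambda$ at field $h$. The first inequality uses (MMP) and (G1), and the second uses Lemma 2.5. The third is (G1), and the last uses (2.1) and Lemma 2.2(b).

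By (2.10), the last sum tends to zero as $\Lambda\uparrow V$. Letting $h\downarrow0$, we find that in every Gibbs state each nonconstant Fourier coefficient of the law of $\theta_o$ has modulus at most $m^*(J)$. So SB implies $m^*(J)>0$. $\square$

## 5. Proof of Theorem 1.3

We first collect the bounds that hold on every transitive graph.

**Lemma 5.1.** *(a) $m(J,h)/h$ increases to $\chi(J)$ as $h\downarrow0$.*

*(b) For $J'\ge J$ and $h>0$,*
$$\frac h{m(J',h)}\ge\frac h{m(J,h)}-d\,(J'-J).$$

*(c) If $\chi=\chi(J)<\infty$ and $h\le\chi^{-3/2}/(dJ+2)$, then $m(J,h)\ge\chi h/2$.*

**Proof.** (a) By (2.1) and Lemma 2.2(b), $m/h=\sum_xG_{ox}(h)$ is nonincreasing in $h$ and at most $\chi$. If $m^*>0$, it tends to infinity. If $m^*=0$, use $2G_{ox}(h)\ge g_{ox}(0)-m^2$ and Fatou's lemma.

(b) In finite volume let $\bar m=\max_xm_x$. Lemma 2.2(c) and (2.1) give $\partial m_x/\partial J\le d\bar m^2/h$ for every $x$. So the derivative of $h/\bar m$ is at least $-d$ almost everywhere. Integrate and let $\Lambda\uparrow V$; by transitivity, $\bar m\to m$.

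(c) Formula (2.9) with $F=1$ gives $m_x^\ell\le\frac12(1-\ell_x)(dJm+h)$. Together with (2.6), this bounds the rate in (2.13) by $\bar k=\frac14(dJm+h)^2$. By (2.11) and (2.8),
$$\frac{m(J,h')}{h'}-\frac mh=\frac12\int(R_{h'}-R_h)\,d\omega\le\frac{\bar k}{h'}\int|\omega|\,\mu_o^{h'}(d\omega)\le2\bar k\chi^2.$$
Let $h'\downarrow0$, and use $m\le\chi h$ and $\chi\ge\frac12$. We obtain
$$\chi-m/h\le\tfrac12(dJ+2)^2\chi^4h^2\le\chi/2.\qquad\square$$

Define $J_c=\inf\{J:m^*(J)>0\}$.

*Proof of (ii).* Letting $h\downarrow0$ in Theorem 3.1 gives
$$J_c\le J+C_1/\chi(J)\qquad(J\ge1/d).\tag{5.1}$$
In particular, $J_c\le1/d+2C_1$.

For $J'>J_c$ we have $\chi(J')=\infty$ by Lemma 5.1(a). Lemma 5.1(b) then gives $1/\chi(J)\le d(J_c-J)$ for $J\le J_c$. This is the lower bound in (ii). It also shows that $\chi(J_c)=\infty$ and, since $\chi(0)=\frac12$, that $J_c\ge2/d$.

The upper bound follows from (5.1) for $J\ge1/d$, and by monotonicity for smaller $J$.

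*Proof of (iii).* For $1/d\le J<J_c$ we have $m^*(J)=0$. Theorem 3.2, with $\bar J=1/d+2C_1$, therefore gives $m(J,h)^3\le C_2h$ for $h\le1$. The function $m(\cdot,h)$ is a supremum of continuous nondecreasing functions, so it is left-continuous. The same bound thus holds at $J_c$. In particular, $m^*(J_c)=0$.

For the lower bound, let $J=J_c-Ah^{2/3}$. By (ii), the constant $A=A(d,\rho)$ can be chosen so that Lemma 5.1(c) applies whenever $J\ge0$. Then
$$m(J_c,h)\ge m(J,h)\ge\tfrac12\chi(J)\,h\ge\frac{h^{1/3}}{2dA}.$$
The remaining values of $h\le1$ are covered by monotonicity.

*Proof of (iv).* Theorem 3.1 at $J_c$, together with (iii), gives
$$m^*(J_c+Ch^{2/3})\ge c\,h^{1/3}\qquad(0<h\le1).$$
This is the lower bound.

For the upper bound, Lemma 5.1(b) and (iii) give
$$\frac h{m(J,h)}\ge c\,h^{2/3}-d\,(J-J_c).$$
For $J>J_c$, choose $h$ so that $c\,h^{2/3}=2d(J-J_c)$. If $h\le1$, then $m^*(J)\le m(J,h)\le C(J-J_c)^{1/2}$. Otherwise the bound follows from $m^*\le1$.

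*Proof of (i).* We have shown that $m^*(J)>0$ exactly when $J>J_c$. Apply Proposition 1.2. $\square$
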